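\documentclass[10pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{propo}{Proposition}[section]
\newtheorem{lemma}[propo]{Lemma}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Epi}{\operatorname{Epi}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\GG}{{\mathbf G}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title[Mapping class group orbits for finite simple groups]{Mapping class group orbits for finite simple groups of bounded rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Pi_g$ be the fundamental group of a closed orientable surface of genus $g$, and let $G$ be a finite simple group of Lie type of rank $r$ over $\FF_q$. We prove that, once $g$ exceeds a bound depending on $r$ alone, two epimorphisms $\Pi_g\to G$ differ by an orientation-preserving automorphism of $\Pi_g$ if and only if they define the same class in $H_2(G,\ZZ)$. Dunfield and Thurston obtained this for $g$ large in terms of $|G|$. Our bound is independent of $q$, and known examples show that it cannot be independent of $r$.

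As an application, mapping class groups of sufficiently large genus are residually alternating. We also obtain a Poisson law for the covers of a random Heegaard splitting of fixed large genus, and show that in large genus a Zariski dense representation into a simply connected complex simple group has a Zariski dense orbit.

The proof combines a linear criterion for generation, a count of traces, and growth in finite simple groups.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma_g$ be a closed oriented surface of genus $g\ge2$, with fundamental group
\[
\Pi_g=\la a_1,b_1,\ldots,a_g,b_g \mid [a_1,b_1]\cdots[a_g,b_g]=1\ra .
\]
Write $\Aut^+(\Pi_g)$ for the group of orientation-preserving automorphisms. Its quotient by the inner automorphisms is the mapping class group $\Mod_g$. For a finite group $\Gamma$, consider the action of $\Aut^+(\Pi_g)$ on the set $\Epi(\Pi_g,\Gamma)$ of epimorphisms. The orbits correspond to the components of the moduli space of connected unramified $\Gamma$-covers of curves of genus $g$. The \emph{Schur class} $\rho_*[\Sigma_g]\in H_2(\Gamma)=H_2(\Gamma,\ZZ)$ of an epimorphism $\rho$ is constant on orbits. The problem is to decide when it is the only invariant. Theorem \ref{main} below does this for simple groups of Lie type, for all finite fields at once, in any genus that is large compared with the rank.

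The following was known about this problem and its analogue for free groups.
\begin{itemize}
\item[(1)] \cite{Ed,Li} The Schur class determines the orbit if $\Gamma$ is abelian. For arbitrary $\Gamma$, it does so after enough handles with trivial image have been added.
\item[(2)] \cite{DT} For each $\Gamma$, the Schur class determines the orbit for all sufficiently large $g$. The proof starts from a pigeonhole argument that needs $g>|\Gamma|$.
\item[(3)] \cite{FL} Each $\Pi_g$ has infinitely many finite simple characteristic quotients. Hence no single genus works for all finite simple groups, and the direct surface analogue of Wiegold's conjecture (see \cite{Lu}) is false.
\item[(4)] \cite{Gi,AG} For the free group $F_n$, the group $\Aut(F_n)$ is transitive on $\Epi(F_n,G)$ if $G=\mathrm{PSL}_2(p)$ with $p\ge5$ and $n\ge3$. It is also transitive if $G$ is simple of Lie type and $n$ is large in terms of the rank. For compact Lie groups see \cite{CDM}.
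\item[(5)] \cite{BGS,Ch} For the one-holed torus and $\mathrm{SL}_2(p)$, with boundary trace $-2$, the action on the nonzero trace triples is transitive for all large $p$.
\end{itemize}

In view of (2)--(4), one asks whether the genus in (2) can be bounded in terms of the rank. We know of no earlier bound independent of the field. The proofs of (4) do not carry over. In a free group one may multiply a generator by any word in the others, whereas a Dehn twist supplies only a cyclic group, whose order might be very small compared with $q$.

To state the answer, let $\mathcal L(r,f)$ be the class of finite perfect groups $\Gamma$ such that $\Gamma/Z(\Gamma)$ is a direct product of at most $f$ simple groups of Lie type of rank at most $r$. Here rank means the rank of the ambient algebraic group. All twisted types are allowed, and the factors may have different characteristics.

\begin{theorem}\label{main}
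For all $r,f\ge1$ there is an integer $g_0(r,f)\ge3$ with the following property. If $\Gamma\in\mathcal L(r,f)$ and $g\ge g_0(r,f)$, then the Schur class induces a bijection
\[
\Epi(\Pi_g,\Gamma)/\Aut^+(\Pi_g)\longrightarrow H_2(\Gamma).
\]
\end{theorem}

Most of the proof goes into finding one handle on which a given epimorphism is trivial.

\begin{theorem}\label{handle}
There is an integer $g_1(r,f)$ such that, for $\Gamma\in\mathcal L(r,f)$ and $g>g_1(r,f)$, every orbit of $\Aut^+(\Pi_g)$ on $\Epi(\Pi_g,\Gamma)$ contains an epimorphism that kills both $a_g$ and $b_g$.
\end{theorem}

\noindent\textbf{Remarks} (1) The theorems concern every epimorphism, and no primes or fields are excluded.

\noindent(2) The dependence on $r$ cannot be removed. For $\Gamma$ simple, the kernel of an epimorphism as in Theorem \ref{handle} has at least $|\Gamma|$ images under $\Mod_g$ (see Section \ref{alt}), while the kernels in \cite{FL} are characteristic.

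\noindent(3) The bounds given by our proof are very large. We do not determine the least admissible genus, even for $r=1$.

\vspace{2mm}
For simply connected groups the Schur class disappears. We obtain a form of strong approximation, in the sense of \cite{BGS}, in every rank.

\begin{corollary}\label{strong}
Let $\GG$ be a simple, simply connected algebraic group of rank $r$ in positive characteristic, and let $\GG(q)$ be an associated finite group of Lie type, with $q>9$. If $g\ge g_0(r,1)$, then $\Aut^+(\Pi_g)$ is transitive on $\Epi(\Pi_g,\GG(q))$.
\end{corollary}

Landesman and Litt \cite{LL} proved that a complex representation of $\Pi_g$ of degree less than $\sqrt{g+1}$ with infinite image has an infinite $\Mod_g$-orbit. Under a stronger and inexplicit hypothesis on $g$, we determine the orbit closure of a dense representation.

\begin{corollary}\label{zar}
Let $\GG$ be a simple, simply connected complex algebraic group of rank $r$, and let $g\ge g_0(r,1)$. If $\rho:\Pi_g\to\GG(\CC)$ has Zariski dense image, then its $\Aut^+(\Pi_g)$-orbit is Zariski dense in $\Hom(\Pi_g,\GG(\CC))$.
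\end{corollary}

Our remaining applications concern the permutation groups induced on the orbits. For a simple group $G$, let $\mathcal N_g(G)$ be the set of normal subgroups of $\Pi_g$ with quotient isomorphic to $G$. The next result was proved in \cite{DT} for $g$ large in terms of $|G|$.

\begin{theorem}\label{altthm}
Let $G$ be a finite simple group of Lie type of rank at most $r$, and let $g\ge g_0(r,6)$. Then $\Mod_g$ induces the alternating group on each of its orbits on $\mathcal N_g(G)$.
\end{theorem}

Since the genus can now be held fixed while $G$ varies, we get a counterpart for surfaces of Gilman's theorem \cite{Gi} on the alternating and symmetric quotients of $\Out(F_n)$.

\begin{corollary}\label{res}
Let $g\ge g_0(1,6)$. Then every nontrivial element of $\Mod_g$ has nontrivial image in some finite alternating quotient of $\Mod_g$.
\end{corollary}

Finally, fix a finite symmetric generating set of $\Mod_g$, and glue two handlebodies of genus $g$ by a random word in these generators. Count the normal subgroups with quotient $G$ in the fundamental group of the resulting $3$-manifold. Let $\mu_{g,G}$ be the limiting distribution of this number as the word length tends to infinity. A Poisson law for fixed $G$ and $g\to\infty$ is proved in \cite{DT}. We can fix the genus instead.

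\begin{corollary}\label{poisson}
Fix $r$ and $g\ge g_0(r,6)$, and let $G$ range over the finite simple groups of Lie type of rank at most $r$. As $|G|\to\infty$, the total variation distance between $\mu_{g,G}$ and the Poisson distribution of mean $|H_2(G)|/|\Out(G)|$ tends to $0$.
\end{corollary}

Our method starts from two ideas behind the zero-one generation laws of Guralnick, Liebeck, L\"ubeck and Shalev \cite{GLLS}. The first is that, up to subfield subgroups, generation is detected by linear spans on finitely many modules, and so is witnessed by boundedly many elements \cite[Lemmas 2.1, 2.2]{GLLS}. The second is that a matrix is recovered from its traces against a spanning set, so that few traces force a small group \cite[Lemma 2.7, Corollary 2.8]{GLLS}. We apply both to the values of simple loops, which do not form a group.

Let $Q$ be the largest order of the value of a suitable simple loop. Traces bound the number of values in a subsurface above by a power of $Q$, and Dehn twists bound it below by another power of $Q$. It follows that in some subsurface these values form an approximate group, to which the product theorem \cite{BGT,PS} applies. Counting elements by traces goes back to Helfgott \cite{He}, and maximizing the order of a twist is part of the strategy of \cite{BGS}. Lemma \ref{moves}(v) and the use of direct powers in Section \ref{alt} follow \cite{DT}.

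Section \ref{prelim} sets up the tools. Theorems \ref{main}, \ref{handle} and Corollaries \ref{strong}, \ref{zar} are proved in Section \ref{proofs}, and the results on alternating quotients and Heegaard splittings in Section \ref{alt}.

\section{Preliminary results on modules, traces and tuples}\label{prelim}

In this section $G$ is a finite non-abelian simple group and $k$ is an algebraically closed field. Modules are finite-dimensional $kG$-modules, and $G$ acts on $\End(E)$ by conjugation for any module $E$. We fix a nontrivial irreducible module $V$, of dimension $d$, and put
\[
U=\End(\End(V)),\qquad W=V\oplus\End(U).
\]

\subsection{Modules}

Call a subset $Y\subseteq G$ \emph{$E$-full} if the images of $Y$ and $G$ span the same subspace of $\End(E)$. Conjugates of an $E$-full set are $E$-full. By Burnside's theorem, a $V$-full set spans $\End(V)$.

\begin{lemma}\label{full}
Let $E$ be a module and $Y\subseteq G$.
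\begin{itemize}
\item[{\rm(i)}] If $\la Y\ra$ is $E$-full, then so is $\la Y_0\ra$ for some $Y_0\subseteq Y$ with $|Y_0|\le(\dim E)^2$.
\item[{\rm(ii)}] If $Y$ is $\End(E)$-full and $1\ne z\in G$, then $\la yzy^{-1}:y\in Y\ra$ is $E$-full.
\end{itemize}
\end{lemma}

\begin{proof}
The span of a subgroup is the algebra generated by any generating set. For (i), adjoin elements of $Y$ one at a time, each lying outside the algebra obtained so far. For (ii), regard $z$ as a vector in the module $\End(E)$. By hypothesis its images under $Y$ and under $G$ have the same span. They therefore generate the same algebra, and the conjugates of $z$ generate $G$.
\end{proof}

The next lemma is the form of \cite[Lemma 2.2]{GLLS} that we need.

\begin{lemma}\label{simple}
There is an integer $J=J(d)$ with the following property. Every $U$-full subgroup $M\le G$ with $|M|>J$ has a normal subgroup $S$ of index at most $J$ which is simple of Lie type of rank at most $d$. Every nontrivial normal subgroup of $M$ contains $S$.
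\end{lemma}

\begin{proof}
By \cite[Theorem 0.2]{LP}, there is $J(d)$ such that every finite subgroup $M$ of $\mathrm{GL}_d(k)$ has normal subgroups $M_2\le M_1$ with $|M:M_1|\le J$, with $M_2$ soluble, and with $M_1/M_2$ a direct product of simple groups of Lie type in the characteristic of $k$. Here $M_1\neq1$.

By Lemma \ref{full}(ii), the nontrivial normal subgroups of $M$ are $\End(V)$-full, and their nontrivial normal subgroups are $V$-full. Two $V$-full subgroups cannot centralize each other, since $d>1$. Hence $M$ has no nontrivial abelian normal subgroup, so $M_2=1$. For the same reason $S=M_1$ has just one simple factor, and every nontrivial normal subgroup of $M$ meets $S$ nontrivially. The rank bound follows from the minimal degrees of representations in the defining characteristic \cite[\S5.4]{KL}.
\end{proof}

\subsection{Traces}

Put $C=d^2(d+1)$.

\begin{lemma}\label{traces}
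Let $Y\subseteq G$ be $V$-full and let $T\ge1$ be real. There are at most $T^C$ elements $x\in G$ such that $yx$ has order at most $T$ for every $y\in Y$.
\end{lemma}

\begin{proof}
Choose a basis $y_1,\ldots,y_{d^2}$ of $\End(V)$ in $Y$. The trace form is non-degenerate and $V$ is faithful, so $x$ is determined by the values $\tr(y_ix)$. The trace of an element of order $j$ is a sum of $d$ roots of $X^j-1$. Thus each of these values has at most $\sum_{j\le T}j^d\le T^{d+1}$ possibilities.
\end{proof}

\subsection{Product sets}

We use the following known results.

\begin{lemma}\label{known}
{\rm(i)} Let $A,B$ be finite nonempty subsets of a group with $|AB|\le K|A|^{1/2}|B|^{1/2}$, where $K\ge2$. Then there are a symmetric set $\Lambda\ni1$ and a set $X$ such that $A\subseteq X\Lambda$, $B\subseteq\Lambda X$, and
\[
|X|\le K^{O(1)},\qquad|\Lambda|\le K^{O(1)}|A|^{1/2}|B|^{1/2},\qquad|\Lambda^j|\le K^{O(j)}|\Lambda|\quad(j\ge1),
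\]
with absolute implied constants.

{\rm(ii)} There is $\delta=\delta(d)>0$ such that every finite simple group $S$ of Lie type of rank at most $d$ has these properties:
\begin{itemize}
\item[{\rm(a)}] if $A$ generates $S$, then $A^3=S$ or $|A^3|\ge\delta|A|^{1+\delta}$;
\item[{\rm(b)}] proper subgroups of $S$ have index greater than $|S|^\delta$;
\item[{\rm(c)}] any three subsets of $S$ of size greater than $|S|^{1-\delta}$ have product $S$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) is \cite[Theorem 4.6]{Ta}, and (ii)(a) is the product theorem \cite{PS,BGT}. By \cite{LaS}, for small $\delta$ every nontrivial irreducible complex character of $S$ has degree at least $|S|^{3\delta}$. This gives (b), and gives (c) by \cite{Go,NP}.
\end{proof}

\begin{lemma}\label{growth}
There is a positive integer $c=c(d)$ with the following property. Let $K\ge2$, and let $A,B,P\subseteq G$ satisfy $AB\subseteq P$ and $|A|,|B|\ge|P|/K>0$. Suppose that $B\supseteq YuZ$, where $Y$ is $\End(U)$-full, $u\in G$, and $Z$ is a subgroup of order at least $K^c$. Then $G$ has a subgroup $S$ such that
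\begin{itemize}
\item[{\rm(i)}] $|N_G(S):S|\le J$;
\item[{\rm(ii)}] every $s\in G$ with $AsB\subseteq P$ normalizes $S$;
\item[{\rm(iii)}] the product of any three subsets of $N_G(S)$ of size at least $|P|/K$ contains a coset of $S$.
\end{itemize}
\end{lemma}

\begin{proof}
Implied constants depend only on $d$, and we take $c$ large compared with them. As $K\ge2$, constants such as $J$ and $1/\delta$ are at most $K^{O(1)}$.

Take $\Lambda,X$ from Lemma \ref{known}(i), and let $M=\la\Lambda\ra$. Passing to a subset, we may assume $|Y|=O(1)$. Put $Z'=uZu^{-1}$. For $y\in Y$ we have $(yZ'y^{-1})yu\subseteq B\subseteq MX$, so $M\cap yZ'y^{-1}$ has index at most $|X|$ in $yZ'y^{-1}$. Hence $Z'\cap\bigcap_{y\in Y}y^{-1}My$ has index at most $K^{O(1)}$ in $Z'$, and so is nontrivial. By Lemma \ref{full}(ii), $M$ is $U$-full. Moreover
\[
|M|\ge|\Lambda|\ge|B|/|X|\ge K^{c-O(1)}.
\]
Let $S$ be the simple normal subgroup of $M$ given by Lemma \ref{simple}. Then $|S|\ge K^{c-O(1)}$. The same lemma, applied to $N_G(S)\ge M$, gives (i).

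By Schreier's lemma, $\Lambda_0=\Lambda^{2J}\cap S$ generates $S$. We have $|\Lambda_0|\ge|\Lambda|/J\ge K^{c-O(1)}$ and $|\Lambda_0^3|\le|\Lambda^{6J}|\le K^{O(1)}|\Lambda_0|$. So Lemma \ref{known}(ii)(a) forces $\Lambda_0^3=S$, and therefore
\begin{equation}\label{size}
|S|\le|M|\le K^{O(1)}|P|.
\end{equation}

For (ii), choose $x,x'\in X$ such that $A'=M\cap x^{-1}A$ and $B'=M\cap Bx'^{-1}$ both have size at least $K^{-O(1)}|P|$. The fibres of the map $A'\times B'\to G$, $(a,b)\mapsto asb$, have size at most $|M\cap sMs^{-1}|$, and its image has size at most $|P|$. Hence $|M\cap sMs^{-1}|\ge K^{-O(1)}|P|$. By (\ref{size}), and since $|M:S|\le J$, the subgroup $S\cap sSs^{-1}$ has index at most $K^{O(1)}$ in $S$. It equals $S$ by Lemma \ref{known}(ii)(b).

Each set in (iii) has at least $|P|/(JK)\ge K^{-O(1)}|S|>|S|^{1-\delta}$ elements in a single coset of $S$. Since these cosets normalize $S$, Lemma \ref{known}(ii)(c) gives (iii).
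\end{proof}

\subsection{Tuples}

We write $[a,b]=aba^{-1}b^{-1}$. Let $\mathcal M_n$ be the group of automorphisms of the free group on $a_1,b_1,\ldots,a_n,b_n$ that fix $\prod_i[a_i,b_i]$. This is the mapping class group of a surface of genus $n$ with one boundary component. It maps onto $\Aut^+(\Pi_n)$. It is generated by the Lickorish twists, each of which involves only two consecutive pairs $(a_i,b_i)$, $(a_{i+1},b_{i+1})$ and fixes the other generators. For these facts see \cite[Chapters 4, 8]{FM}.

Let $\Gamma$ be a finite group. A \emph{handle} is a pair $(a,b)\in\Gamma^2$, and a \emph{tuple of genus $n$} is a sequence $x$ of $n$ handles. Write $\la x\ra$ for the subgroup generated by its entries, and $\partial x$ for the ordered product of the commutators of its handles. Write $xy$ for concatenation, and $x^u$ for the tuple obtained by replacing each entry $a$ by $u^{-1}au$.

Regarding tuples as homomorphisms from a free group, we write $x\sim y$ if they lie in one $\mathcal M_n$-orbit. This relation respects concatenation and preserves $\la x\ra$ and $\partial x$. Put $e=(1,1)$, and say that $x$ \emph{has a trivial handle} if $x\sim ye$ for some $y$. The members of $\Epi(\Pi_g,\Gamma)$ are the generating tuples of genus $g$ with $\partial x=1$.

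We shall use four kinds of move:
\begin{align}
(a,b)&\sim(ab,b),\qquad(a,b)\sim(aba^{-1},a^{-1});\label{m1}\\
xy&\sim y\,x^{\partial y},\qquad xy\sim y^{(\partial x)^{-1}}x;\label{m2}\\
(a,b)\,y&\sim(a,\tau b)\,y^{\tau^{-1}},\quad\hbox{where }\tau=ba^{-1}b^{-1}\partial y;\label{m3}\\
(a,b)(a',b')&\sim(aa',\beta)(\beta a'\beta^{-1},b'\beta^{-1}),\quad\hbox{where }\beta=a'^{-1}ba'.\label{m4}
\end{align}
To verify these, take the entries on the left to be free generators. The entries on the right then have the same value of $\partial$ and generate the same group, so they form a basis. (In (\ref{m3}), the formula for $\tau$ evaluated on the new entries returns $\tau$.)

By (\ref{m2}), consecutive blocks of a tuple can be permuted at will, at the cost of conjugating them. Any one chosen block can be moved left or right without being changed.

For a nonempty tuple $x$, let $P(x)\subseteq\Gamma$ be the set of first entries of the tuples equivalent to $x$. Geometrically, these are values of non-separating simple loops. Note that $P(x^u)=P(x)^u$.

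\begin{lemma}\label{moves}
Let $x,y$ be nonempty tuples.
\begin{itemize}
\item[{\rm(i)}] If $\partial y=1$, then $xy\sim yx$.
\item[{\rm(ii)}] $(a,1)x\sim(au,1)x$ for all $a\in\Gamma$ and $u\in\la x\ra$.
\item[{\rm(iii)}] $P(xy)$ contains $P(x)$, $P(y)$ and $P(x)P(y)$.
\item[{\rm(iv)}] $P(x)$ generates $\la x\ra$. If $u\in P(x)$, then $P(x)$ contains a left coset of $\la u\ra$. If $1\in P(x)$, then $x\sim(b,1)x'$ for some $b,x'$.
\item[{\rm(v)}] If $|P(x)|\le m$ for an integer $m$, and $x$ has genus at least $(m+1)^2$, then $x$ has a trivial handle.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) is a case of (\ref{m2}). For (ii), use (i) to place $(a,1)$ just before a handle $(a',b')$ of $x$. Then (\ref{m4}) replaces $a$ by $aa'$ and changes nothing else. Applying (\ref{m1}) before this move, and its inverse after, replaces $a$ by $aa'b'$ instead. The elements $a'$, $a'b'$ generate the finite group $\la x\ra$, so (ii) follows.

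In (iii), the first inclusion is clear and the second follows from (\ref{m2}). If $x\sim(a,b)x'$ and $y\sim(a',b')y'$, move $(a',b')$ to the left of $x'$ and apply (\ref{m4}). This gives the third.

By (iii) and (\ref{m1}), $P(x)$ contains $a\la b\ra$ for every handle $(a,b)$ of every tuple equivalent to $x$. Together with $(u,b)\sim(ubu^{-1},u^{-1})$, this proves (iv).

For (v), cut $x$ into $m+1$ blocks of genus at least $m+1$. Let $a_1,a_2,\ldots$ be the first entries of the handles of one block $y$. The products $a_1\cdots a_j$ lie in $P(x)$, so two of them coincide. Hence some $a_{i+1}\cdots a_j$ equals $1$, and $1\in P(y)$. By (iv), $x$ is equivalent to a tuple containing $m+1$ handles $(u_i,1)$. All the $u_i$ lie in $P(x)$, so two are equal, and (ii) turns one of these handles into $e$.
\end{proof}

\section{Proof of Theorems \ref{main}, \ref{handle} and first corollaries}\label{proofs}

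\subsection{Proof of Theorem \ref{handle}}

We first show that one full tuple can be turned into many full blocks.

\begin{lemma}\label{spread}
Let $\theta:\Gamma\to G$ be a homomorphism from a finite group to a finite non-abelian simple group. Let $\Delta$ be a normal subgroup of $\Gamma$, let $E$ be a $kG$-module, and let $m\ge1$. Suppose that $x,y$ are tuples in $\Gamma$, with $x$ possibly empty, such that $\theta\la xy\ra$ is $\End(E)$-full and $y$ has entries in $\Delta$. If the genus of $y$ is large enough in terms of $m$ and $\dim E$, then
\[
xy\sim z\,y_1\cdots y_m,
\]
where $\theta\la z\ra$ is $\End(E)$-full, the $y_j$ are nonempty with entries in $\Delta$, and either every $\theta\la y_j\ra$ is trivial or every $\theta P(y_j)$ is $E$-full.
\end{lemma}

\begin{proof}
Put $D=(\dim E)^2$. Let $\mathcal A$ be the span of $G$ in $\End(E)$, and $\mathcal A(w)$ the span of $\theta\la w\ra$. By a \emph{run of length $t$} we mean an expression $xy\sim zy_1\cdots y_t$ in which the $y_j$ are nonempty and have entries in $\Delta$. It is \emph{homogeneous} if all the algebras $\mathcal A(y_j)$ are equal. Unwanted blocks of a run can be absorbed into $z$ by (\ref{m2}), leaving any chosen consecutive set of blocks unchanged.

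\emph{Step 1: a run of length $t^D$ yields a homogeneous run of length $t$, whose blocks are concatenations of the old ones.} Divide the run into $t$ parts with equally many blocks. If each part has the same algebra as their concatenation, we are done. Otherwise pass to a part with a smaller algebra and repeat. The dimension cannot drop $D$ times.

\emph{Step 2: enlarging the algebra.} Take a homogeneous run $zy_1\cdots y_{2t}$ with algebra $\mathcal B\ne\mathcal A$, in which some $\theta\la y_j\ra$ is nontrivial. We produce a run of length $t$ whose algebras all have dimension greater than $\dim\mathcal B$.

By Lemma \ref{full}(ii), $\theta\la xy\ra$ does not normalize $\mathcal B$. The entries of the $y_j$ normalize it, so $z$ has a handle $(a,b)$ such that $\la a,b\ra$ does not. The elements $ba^{-1}b^{-1}$ and $b(ab)^{-1}b^{-1}$ generate $\la a,b\ra$. Hence, after applying (\ref{m1}) if necessary, $ba^{-1}b^{-1}$ does not normalize $\mathcal B$. Move $y_1\cdots y_t$ next to this handle, apply (\ref{m3}), and move it back. We obtain a run
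\[
z'\,y_1'\cdots y_t'\,y_{t+1}\cdots y_{2t}
\]
in which each $\mathcal A(y_j')$ is a conjugate of $\mathcal B$ different from $\mathcal B$.

For $j=t,t-1,\ldots,1$, move $y_j'$ past $y_{t+1}\cdots y_{t+j-1}$ by the first move in (\ref{m2}). This conjugates $y_j'$ by an element normalizing $\mathcal B$, and changes no other block. The result is a run with $t$ blocks $y_j''y_{t+j}$, and the algebra of each properly contains $\mathcal B$.

\emph{Step 3: conclusion.} Begin with the run formed by the handles of $y$, and alternate Steps 1 and 2. Step 2 can be applied at most $D$ times. So if $y$ is long enough, we reach a run of length $D(m+D^2)$ in which either all blocks have trivial image or all have algebra $\mathcal A$.

In the second case, let $L_j$ be the span of $\theta P(y_1\cdots y_j)$. By Lemma \ref{moves}(iii), $L_{j+1}\supseteq L_j+L_j\,\theta P(y_{j+1})$. If $L_{j+1}=L_j$, then $L_j$ is a right ideal of $\mathcal A$ by Lemma \ref{moves}(iv). It contains a unit, so $L_j=\mathcal A$. It follows that $L_D=\mathcal A$.

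Thus in either case, grouping the blocks $D$ at a time gives $m+D^2$ blocks of the required kind. By Lemma \ref{full}(i), some $D^2$ entries of the whole tuple generate a subgroup with $\End(E)$-full image. Choose $D^2$ blocks which, together with $z$, contain these entries, and move them to the left, unchanged, to join $z$. The other $m$ blocks are merely conjugated.
\end{proof}

Now let $G,V,d,U,W$ be as in Section \ref{prelim}. Call a tuple $x$ in $G$ \emph{ample} if $\la x\ra$ is $\End(W)$-full, and \emph{rich} if $P(x)$ is $W$-full. If $x$ is rich, then $P(x)$ is both $V$-full and $\End(U)$-full.

\begin{propo}\label{key}
There is an integer $n(d)$ such that every ample tuple in $G$ of genus at least $n(d)$ has a trivial handle.
\end{propo}

\begin{proof}
With $J,C,c$ as in Section \ref{prelim}, set
\[
\varepsilon=\frac1{2Cc},\qquad\ell=3(J^2+J+1)+2,\qquad t=\ell^{\,C/\varepsilon}.
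\]
Choose an integer $Q_0$ with $Q_0^\varepsilon\ge2$ and $Q_0^{1/2}>td^{2t}$, and put $m=\max\{2t+1,(Q_0^C+1)^2\}$. All of these depend only on $d$. Let $x$ be an ample tuple whose genus is large enough for the applications of Lemma \ref{spread} below, and assume that $x$ has no trivial handle.

\emph{Step 1: an upper bound.} Consider all expressions $x\sim zy$ with $z$ ample and $y$ nonempty. These exist by Lemma \ref{spread}. Let $Q$ be the largest order of an element of any of the sets $P(y)$ that arise. By Lemmas \ref{moves}(iii) and \ref{traces},
\begin{equation}\label{upper}
\hbox{if $x\sim zyw$ with $z$ ample, $y$ rich and $w$ nonempty, then }|P(w)|\le Q^C.
\end{equation}

Take an expression attaining $Q$, and move the relevant handle to the far right. This gives $x\sim z_0h$, where $z_0$ is ample and $h$ is a handle whose first entry has order $Q$. By Lemma \ref{moves}(iv), $|P(h)|\ge Q$. Applying Lemma \ref{spread} to $z_0$, with $\Gamma=\Delta=G$ and $E=W$, we get
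\[
x\sim z\,y_1\cdots y_m\,h
\]
with $z$ ample and each $y_j$ rich. If $Q\le Q_0$, then $y_2\cdots y_mh$ has a trivial handle, by (\ref{upper}) and Lemma \ref{moves}(v). Hence $Q>Q_0$. Put $K=Q^\varepsilon\ge2$ and $T=K^c=Q^{1/(2C)}$.

\emph{Step 2: many handles of large order.} Denote the last $t$ of the blocks $y_j$ by $y_1',\ldots,y_t'$. For each $j$, choose a basis $Y_j\subseteq P(y_j')$ of $\End(V)$. Call $u\in G$ \emph{bad} if, for some $j$ and some $s_i\in Y_i$ $(j<i\le t)$, the element $s\,s_{j+1}\cdots s_tu$ has order at most $T$ for every $s\in Y_j$. By Lemma \ref{traces}, the number of bad elements is at most
\[
td^{2t}T^C=td^{2t}Q^{1/2}<Q.
\]
So some $u\in P(h)$ is not bad. We can then choose $s_t,\ldots,s_1$ in turn, with $s_j\in Y_j$, so that every $s_j\cdots s_tu$ has order greater than $T$.

By (\ref{m2}), $y_1'\cdots y_t'h$ is equivalent to a tuple beginning with $t+1$ handles whose first entries are $s_1,\ldots,s_t,u$. Apply (\ref{m4}) to the handles in positions $j,j+1$, for $j=t,t-1,\ldots,1$. Afterwards the first entry in position $j$ is conjugate to $s_j\cdots s_tu$.

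At least $t+1$ rich blocks have not been touched. Permuting blocks, we arrive at
\[
x\sim z\,y\,w_1\cdots w_t\,w,
\]
where $y$ is rich, and each $w_j$ consists of a rich block followed by a handle whose first entry has order greater than $T$. By Lemma \ref{moves}(iii),(iv), each $P(w_j)$ contains a set $Yu'Z$ with $Y$ an $\End(U)$-full set, $u'\in G$, and $Z$ a cyclic group of order greater than $K^c$. By (\ref{upper}), $|P(w_1\cdots w_t)|\le Q^C=K^{C/\varepsilon}$.

\emph{Step 3: an approximate group.} Start with $v=w_1\cdots w_t$, and write $v=v_1\cdots v_\ell$, with equally many $w_j$ in each part. If $|P(v_i)|<|P(v)|/K$ for some $i$, replace $v$ by $v_i$ and repeat. After $C/\varepsilon$ replacements we would have a single $w_j$ with $|P(w_j)|<1$. So the process stops earlier, at a tuple $v=v_1\cdots v_\ell$ with
\[
|P(v_i)|\ge|P(v)|/K\qquad(1\le i\le\ell).
\]
Lemma \ref{growth} applies with $A=P(v_1)$, $B=P(v_\ell)$ and $P=P(v)$. Let $S$ be the subgroup it provides. For $1<i<\ell$ we have $A\,P(v_i)\,B\subseteq P$. Hence $P(v_i)$, and therefore $\la v_i\ra$, lies in $N_G(S)$.

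\emph{Step 4: a trivial handle.} Group $v_2,\ldots,v_{\ell-1}$ into $J^2+J+1$ consecutive triples. By Lemma \ref{growth}(iii), for each triple $v'$ the set $P(v')$ contains a coset of $S$. Set the last triple aside; its entries generate a group containing $S$. Divide the others into $J+1$ batches of $J$ consecutive triples.

The group $N_G(S)/S$ has order at most $J$, so any sequence of $J$ of its elements has a nonempty consecutive subsequence with trivial product. Thus $1\in P(v'')$ for each batch $v''$. By Lemma \ref{moves}(iv), each batch is equivalent to a tuple with a handle $(u_i,1)$, where $u_i\in N_G(S)$. Two of the $J+1$ elements $u_i$, say $u_1$ and $u_2$, lie in the same coset of $S$. Then $u_1$ lies in the group generated by $u_2$ and the last triple. By Lemma \ref{moves}(ii), $(u_1,1)$ can be replaced by $e$. This is the required contradiction.
\end{proof}

Theorem \ref{handle} is the case $\partial x=1$ of the next result.

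\begin{propo}\label{all}
There is an integer $g_1(r,f)\ge1$ such that, for $\Gamma\in\mathcal L(r,f)$, every generating tuple $x$ in $\Gamma$ of genus greater than $g_1(r,f)$ has a trivial handle.
\end{propo}

\begin{proof}
Let $G_1,G_2,\ldots$ be the simple factors of $\Gamma/Z(\Gamma)$. Each has a nontrivial irreducible module of dimension at most $4r^2$, namely a composition factor of the adjoint module. Let $n$ be the maximum of $n(d)$ for $d\le4r^2$, and let $\Delta_i$ be the kernel of $\Gamma\to G_1\times\cdots\times G_i$.

We claim that, for each $i$ and $m$, every generating tuple of sufficiently large genus (in terms of $r,i,m$) is equivalent to one whose last $m$ handles have entries in $\Delta_i$. This is clear for $i=0$. Assume it for $i-1$. Apply Lemma \ref{spread} with $\theta:\Gamma\to G_i$, $\Delta=\Delta_{i-1}$ and $E=\End(W)$, where $W$ is formed from the chosen module of $G_i$, so as to obtain $mn$ blocks. If their images are trivial, the claim holds. Otherwise, grouping them $n$ at a time gives $m$ blocks with entries in $\Delta_{i-1}$, whose images are ample of genus at least $n$. By Proposition \ref{key}, each of these blocks is equivalent to one containing a handle with entries in $\Delta_{i-1}\cap\ker\theta=\Delta_i$. Moving these handles to the right proves the claim.

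So we may assume that $x$ ends in a long block with entries in $Z(\Gamma)$. The centre is a quotient of the product of the Schur multipliers of the $G_i$, so its order is bounded in terms of $r,f$ \cite[Theorem 5.1.4]{KL}. Lemma \ref{moves}(v) finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

It remains to show that trivial handles can be cancelled. This is a formal consequence of their existence.

\begin{lemma}\label{cancel}
Let $\Gamma$ be a finite group and $n\ge1$. Suppose that every generating tuple of genus greater than $n$ has a trivial handle. If $x,x'$ are generating tuples of genus $g\ge7n$, and $xe^i\sim x'e^i$ for some $i$, then $x\sim x'$.
\end{lemma}

\begin{proof}
Removing trivial handles shows that $\Gamma$ has generators $u_1,\ldots,u_{2n}$. Put $R=(u_1,1)\cdots(u_{2n},1)$. By Lemma \ref{moves}(i), $R$ and $e$ commute with all tuples up to equivalence. By Lemma \ref{moves}(ii), $ye^{2n}\sim yR$ whenever $y$ generates $\Gamma$. Hence
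\begin{equation}\label{normal}
\begin{array}{c}
\hbox{every generating tuple of genus $j\ge3n$ is equivalent to}\\
\hbox{$R\,y\,e^{j-3n}$ for some $y$ of genus $n$.}
\end{array}
\end{equation}

Let $\mathcal T$ be the set of all tuples of genus $n$. For $y\in\mathcal T$ and a handle $h$, use (\ref{normal}) to choose $y*h\in\mathcal T$ with $Ryh\sim R(y*h)e$. For a tuple $v$ of genus $j$, define $y*v$ by applying the handles of $v$ in order. Then
\begin{equation}\label{star}
R\,y\,v\sim R\,(y*v)\,e^j.
\end{equation}
For $y,y'\in\mathcal T$, write $y\approx y'$ if $Ryw\sim Ry'w$ for every tuple $w$ of genus $4n$. This is an equivalence relation, with two properties:
\begin{itemize}
\item[(a)] if $Rye^j\sim Ry'e^j$ for some $j\le3n$, then $y\approx y'$;
\item[(b)] if $y\approx y'$, then $y*h\approx y'*h$ for every handle $h$.
\end{itemize}
Indeed, given $w$ of genus $4n$, (\ref{normal}) provides $w'\in\mathcal T$ with $Rw\sim Re^{3n}w'$. So $Ryw\sim Rye^{3n}w'$ for every $y\in\mathcal T$, which gives (a). It also gives
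\[
R(y*h)w\sim R(y*h)e^{3n}w'\sim R\,y\,(he^{3n-1}w').
\]
The last bracket has genus $4n$ and does not depend on $y$, so (b) follows.

By (a) and (\ref{star}), $y*e\approx y$, and $y*v\approx y*v'$ whenever $v\sim v'$ have genus $2$. Each $\mathcal M_j$ is generated by automorphisms involving two consecutive handles. So (b) shows that the $\approx$-class of $e^n*v$ is unchanged when $v$ is replaced by an equivalent tuple, or by $ve$.

Now write $x\sim Rye^{g-3n}$ and $x'\sim Ry'e^{g-3n}$, with $y,y'\in\mathcal T$. By the hypothesis and the last paragraph, $e^n*(Ry)\approx e^n*(Ry')$. By (\ref{star}),
\[
R\,\bigl(e^n*(Ry)\bigr)\,e^{3n}\sim Re^nRy\sim Rye^{3n},
\]
so $e^n*(Ry)\approx y$ by (a), and likewise for $y'$. Thus $y\approx y'$. Taking $w=e^{4n}$ and using $g-3n\ge4n$, we obtain $x\sim x'$.
\end{proof}

We can now prove Theorem \ref{main}, with $g_0(r,f)=7g_1(r,f)$. Livingston's theorem (\cite{Li}; see also \cite[\S6]{DT}) states that two epimorphisms from closed oriented surface groups onto a finite group with the same Schur class become equivalent after trivial handles are added. Injectivity therefore follows from Proposition \ref{all} and Lemma \ref{cancel}.

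Every class in $H_2(\Gamma)$ is represented by a tuple $x$ of some genus with $\partial x=1$. Adding handles of the form $(u,1)$ does not alter the class, so we may assume that $x$ generates $\Gamma$ and has genus at least $g$. Removing trivial handles by Proposition \ref{all} brings the genus down to $g$. This proves surjectivity. \qed

\subsection{Proof of Corollaries \ref{strong} and \ref{zar}}

$\;$

\vspace{2mm}
\noindent\textbf{Corollary \ref{strong}}: For $q>9$ the group $\GG(q)$ is quasisimple with trivial Schur multiplier \cite[Theorem 5.1.4]{KL}. Apply Theorem \ref{main}.

\vspace{2mm}
For Corollaries \ref{zar} and \ref{poisson} we need a count due to Liebeck and Shalev \cite{LS}. Fix $g\ge2$. They show that $|\Hom(\Pi_g,\Gamma)|=(1+o(1))|\Gamma|^{2g-1}$ for quasisimple $\Gamma$, and that almost all homomorphisms from $\Pi_g$ to a large finite simple group are surjective. A homomorphism to a quasisimple group is surjective if it is so modulo the centre. As centres in $\mathcal L(r,1)$ have bounded order, it follows that
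\begin{equation}\label{count}
|\Epi(\Pi_g,\Gamma)|=(1+o(1))|\Gamma|^{2g-1}\qquad(\Gamma\in\mathcal L(r,1),\ |\Gamma|\to\infty).
\end{equation}

\vspace{2mm}
\noindent\textbf{Corollary \ref{zar}}: Regard $\GG$ as a Chevalley group scheme, and put $s=(2g-1)\dim\GG$. By \cite{LS}, the variety $\Hom(\Pi_g,\GG(\CC))$ has dimension $s$ and a unique component of that dimension. Being a fibre of a morphism $\GG^{2g}\to\GG$, it has no smaller components, so it is irreducible.

Suppose that the orbit closure $Y$ has dimension less than $s$. Choose a finitely generated ring $\mathcal O\subset\CC$ over which $\rho$ and $Y$ are defined. Irreducibility on the finitely many modules of \cite[Lemma 2.2]{GLLS} is an open condition, which holds for $\rho$, and for large $p$ it fails for every proper subgroup of $\GG(\FF_p)$. So after inverting an element of $\mathcal O$, every homomorphism $\mathcal O\to\FF_p$ turns $\rho$ into an epimorphism onto $\GG(\FF_p)$. We may also assume that it turns $Y$ into a variety of dimension less than $s$ and of bounded degree. Such homomorphisms exist for infinitely many $p$.

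By Corollary \ref{strong}, the reduction of $Y$ contains all of $\Epi(\Pi_g,\GG(\FF_p))$, which has $(1+o(1))p^s$ elements by (\ref{count}). But this reduction has only $O(p^{s-1})$ points over $\FF_p$, a contradiction.

\section{Alternating quotients}\label{alt}

\noindent\textbf{Proof of Theorem \ref{altthm}}

\vspace{2mm}
Let $\Omega$ be an orbit on $\mathcal N_g(G)$. By Theorem \ref{handle} it contains the kernel of a tuple $xe$. By Lemma \ref{moves}(ii) it then contains the kernels of all the tuples $x(u,1)$ with $u\in G$. These kernels are distinct, since an automorphism of $G$ fixing the entries of $x$ is trivial. So $|\Omega|\ge|G|\ge60$.

Take two sequences of six distinct members of $\Omega$. Since $\Omega$ is an orbit, all twelve are kernels of epimorphisms with one and the same Schur class. Epimorphisms onto a non-abelian simple group with distinct kernels combine to give an epimorphism onto the direct product. So the two sequences yield two members of $\Epi(\Pi_g,G^6)$. As $G$ is perfect, $H_2(G^6)=H_2(G)^6$, and these two epimorphisms have the same Schur class. By Theorem \ref{main} they lie in one orbit.

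Thus $\Mod_g$ is $6$-transitive on $\Omega$. A finite $6$-transitive group is alternating or symmetric, by the classification of finite simple groups \cite{Ca}. Since $\Mod_g$ is perfect for $g\ge3$ \cite[Chapter 5]{FM}, the induced group is alternating. \qed

\vspace{4mm}
\noindent\textbf{Proof of Corollary \ref{res}}

\vspace{2mm}
Let $\varphi\in\Aut^+(\Pi_g)$ represent a nontrivial mapping class. For $g\ge3$, $\Mod_g$ acts faithfully on Teichm\"uller space. So there are a discrete faithful representation $\rho:\Pi_g\to\mathrm{SL}_2(\mathbb R)$ and an element $\gamma$ with
\[
\alpha=(\tr\rho(\gamma))^2-(\tr\rho(\varphi\gamma))^2\ne0.
\]
By Dickson's list, the law $[[x_1,x_2],[x_3,x_4]]^{30}=1$ holds in every proper subgroup of $\mathrm{PSL}_2(p)$ for $p\ge5$. Choose a nontrivial value $\gamma'$ of this word in $\Pi_g$. Then $\alpha'=(\tr\rho(\gamma'))^2-4\ne0$.

The ring generated by the matrix entries of $\rho$ and by $(\alpha\alpha')^{-1}$ maps onto $\FF_p$ for some $p\ge5$. The induced map $\Pi_g\to\mathrm{PSL}_2(p)$ is surjective, because $\alpha'$ does not vanish. The squared trace is invariant under $\Aut(\mathrm{PSL}_2(p))=\mathrm{PGL}_2(p)$, and $\alpha$ does not vanish, so $\varphi$ moves the kernel of this map. Theorem \ref{altthm}, applied to the orbit of this kernel, gives the required quotient. \qed

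\vspace{4mm}
\noindent\textbf{Proof of Corollary \ref{poisson}}

\vspace{2mm}
We argue as in \cite{DT}. Let $\Omega\subseteq\mathcal N_g(G)$ consist of the kernels of the epimorphisms of Schur class $0$. By Theorem \ref{main}, it is a single orbit. Let $\mathcal E\subseteq\Omega$ consist of the kernels of those that factor through the free fundamental group of the handlebody. For the manifold with gluing map $\varphi$, the number to be counted is $|\mathcal E\cap\varphi\mathcal E|$.

By Theorem \ref{altthm}, our random words define a random walk on $\mathrm{Alt}(\Omega)$. This group is perfect, so the walk converges to the uniform distribution. Hence $\mu_{g,G}$ is the hypergeometric distribution of $|\mathcal E\cap\mathcal E'|$, where $\mathcal E'$ is a uniformly random subset of $\Omega$ of size $|\mathcal E|$.

Almost all $g$-tuples generate $G$ (see for instance \cite[Corollary 3]{GLLS}). An epimorphism has Schur class $0$ exactly when it lifts to the universal central extension of $G$, and it then has $|H_2(G)|^{2g}$ lifts. Using (\ref{count}), we get
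\[
|\mathcal E|=(1+o(1))\frac{|G|^g}{|\Aut(G)|},\qquad|\Omega|=(1+o(1))\frac{|G|^{2g-1}}{|H_2(G)|\,|\Aut(G)|}.
\]
So $|\mathcal E|/|\Omega|\to0$, while the mean $|\mathcal E|^2/|\Omega|=(1+o(1))|H_2(G)|/|\Out(G)|$ stays bounded. The Poisson approximation to the hypergeometric distribution completes the proof. \qed

\end{document}
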